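# The Einstein vacuum equations with U(1) symmetry: large data, well-posedness in $H^{3/2}$, and existence in $H^{4/3+}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $3+1$ Einstein vacuum equations with a translational Killing field in the elliptic gauge, with no smallness or polarization assumption. We prove local well-posedness in $H^s$ for $s\ge 3/2$, endpoint included. We also prove that for every $s>4/3$ the lifespan is controlled at the $H^s$ level, and that $H^s$ data have $H^s$ solutions. The previous thresholds were $H^3$ with small data in this gauge, and $H^{7/4+}$ in wave coordinates. In particular, arbitrary interactions of large, non-polarized impulsive gravitational waves exist locally in this symmetry class.

## 1. Introduction

### 1.1. The equations

For a metric $e^{-2\varphi}g+e^{2\varphi}(dx^3+\mathcal A)^2$ with Killing field $\partial_3$ and twist potential $\omega$, the vacuum equations reduce to a $2+1$ Einstein–wave map system for $g$ and $u=(\varphi,\omega)$:
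$$\operatorname{Ric}(g)=u^*h,\qquad D^\mu\partial_\mu u=0,\qquad h=2\,d\varphi^2+\tfrac12e^{-4\varphi}d\omega^2. \tag{1}$$
In the *elliptic gauge* the slices $\{t\}\times\mathbb R^2$ are maximal and
$$g=-N^2dt^2+e^{2\gamma}|dx+\beta\,dt|^2. \tag{2}$$
Let $H$ be the second fundamental form, which is symmetric and trace-free. Spatial indices are contracted with the Euclidean metric. Vectors along $u$ are measured with $h$ and differentiated with its connection $D$. Put
$$p=e^{2\gamma}N^{-1}(\partial_t-\beta\cdot\nabla)u,\quad j_k=h(p,\partial_ku),\quad \vartheta=|p|^2+|H|^2,\quad a=Ne^{-2\gamma},$$
and $(L\beta)_{ik}=\partial_i\beta_k+\partial_k\beta_i-\delta_{ik}\operatorname{div}\beta$. By the formulas in [1, Appendix A], the system (1) in this gauge is equivalent to the elliptic equations
$$\partial_iH_{ik}=-j_k,\qquad -\Delta\gamma=\rho:=\tfrac12|\nabla u|^2+\tfrac12e^{-2\gamma}\vartheta,\qquad \Delta N=e^{-2\gamma}\vartheta N,\qquad L\beta=2aH, \tag{3}$$
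together with the evolution equations
$$\partial_tu=\beta\cdot\nabla u+ap,\qquad D_tp=D_k(\beta^kp+N\partial_ku), \tag{4a}$$
$$\partial_t\gamma=\beta\cdot\nabla\gamma+\tfrac12\operatorname{div}\beta,\qquad \partial_tH=W. \tag{4b}$$
Here, with TF denoting the trace-free part,
$$W_{ik}=\beta\cdot\nabla H_{ik}+\big[H_{il}\partial_k\beta^l+H_{kl}\partial_i\beta^l-\partial_i\partial_kN+\partial_i\gamma\,\partial_kN+\partial_k\gamma\,\partial_iN-Nh(\partial_iu,\partial_ku)\big]^{TF}.$$

Fix a smooth $\chi\ge0$, supported in the unit ball, with $\int\chi=1$.

**Data.** Let $s\ge4/3$. A *datum of class $H^s$* is a solution of (3) on $\mathbb R^2$ in which $(u,p)\in H^s\times H^{s-1}$ is compactly supported, $\gamma,N,\beta$ are continuous, $\int\chi N=1$, $\int\chi\beta=0$, and at infinity
$$H=O(|x|^{-2}),\qquad \gamma=-\alpha\log\langle x\rangle+O(1)\ \text{ with }\alpha<1,\qquad N=O(\log|x|),\qquad \beta=o(|x|).$$
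The slice is asymptotic to a cone of deficit angle $2\pi\alpha$, and every deficit angle below $2\pi$ is allowed. The two integral conditions fix the time parameter and the motion of the origin. We will see that a datum is determined by $(u,p)$ and $m=\int\chi\gamma$.

Let $R\ge1$ be the least radius with $\operatorname{supp}(u,p)\subset \overline B_R$. We measure a datum by
$$M_s=R+|m|+(1-\alpha)^{-1}+\|(u,p)\|_{H^s\times H^{s-1}},\qquad M_*=R+|m|+(1-\alpha)^{-1}+\|(\nabla u,p)\|_{L^3}.$$
A bound on $M_s$ gives a bound on $M_*$.

**Solutions.** A *solution of class $H^s$* on $[0,T]$ is a family of data such that $\sup_tM_s<\infty$, $(u,p,m)\in C([0,T];H^{4/3}\times H^{1/3}\times\mathbb R)$, and (4) holds in distributions.

### 1.2. Previous results

Huneau and Luk [2] proved local well-posedness in this gauge for polarized data ($\omega=0$) that lie in $H^4$ and are small in $W^{1,\infty}$. Touati [1] treated non-polarized data that lie in $H^3$ and are small in $W^{1,4}$. He also showed that at a breakdown time either the $H^2$ norm blows up or the smallness is lost. Well-posedness in $H^2$ was left open there. His theorem is the local theory used in the recent work [3] on Burnett's conjecture. The constraints were solved for small data by Huneau [4]. For compact surfaces, Choquet-Bruhat and Moncrief [5] proved local existence at the $H^2$ level.

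To my knowledge, the lowest regularity known for (1) in any gauge is $s>7/4$. It follows from the general theorem of Smith and Tataru [6], as noted in [8]. Without symmetry the best result is the bounded $L^2$ curvature theorem [7], at $s=2$. The scaling exponent of (1) is $s=1$.

Impulsive gravitational waves barely fail to lie in $H^{3/2}$, so they are outside all these results. Luk and Rodnianski [9] treated two interacting impulsive waves without symmetry. Luk and Van de Moortel [8] treated three transversal waves of small amplitude in polarized $U(1)$ symmetry.

### 1.3. New results

**Theorem 1 (lifespan and existence).** *Let $s>4/3$ and $M<\infty$. There is $T=T(s,M)>0$ such that every datum with $M_s\le M$ is the initial value of a solution of class $H^s$ on $[0,T]$. If the datum is of class $H^{s'}$ with $s'\ge s$, then so is this solution, and $\sup_{[0,T]}M_{s'}$ is bounded in terms of $s,s',M$ and $M_{s'}(0)$. If the datum is smooth, the solution is smooth on $[0,T]$.*

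**Theorem 2 (well-posedness).** *Let $s\ge3/2$. Solutions of class $H^s$ are determined by their initial data, and satisfy $(u,p)\in C([0,T];H^s\times H^{s-1})$. On data with $M_s\le M$, the solution map is continuous from $(u,p,m)\in H^s\times H^{s-1}\times\mathbb R$ to $C([0,T];H^s\times H^{s-1}\times\mathbb R)$.*

Both proofs use the *Kato norm*
$$\|f\|_K^2=\sup_{x\in\mathbb R^2}\int\frac{|f(y)|^2}{|x-y|}\,dy.$$

**Theorem 3 (breakdown).** *Suppose a smooth solution has maximal time of existence $T_*<\infty$. Then $M_s(t)\to\infty$ as $t\to T_*$ for every $s>4/3$. If $M_*(t)$ stays bounded, then both scale-invariant integrals*
$$\int_0^{T_*}\|(\nabla u,p)\|_K^2\,dt,\qquad \int_0^{T_*}\|(\nabla u,p)\|_{L^4}^2\,dt$$
*are infinite.*

The next statement solves the constraints for large data.

**Proposition 4.** *Let $(u,p)\in H^s\times H^{s-1}$, $s\ge4/3$, be compactly supported, with $\int j=0$ and $\alpha_0:=\frac1{4\pi}\int|\nabla u|^2<1$. If $p\not\equiv0$, then $(u,p)$ belongs to a datum with any prescribed $\alpha\in(\alpha_0,1)$. If $p\equiv0$, it belongs to a datum with $\alpha=\alpha_0$.*

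Both hypotheses are necessary, as one sees by integrating the first two equations in (3).

Compactly supported functions in $BV\cap L^\infty$ lie in $H^\sigma$ for all $\sigma<1/2$. Theorem 1 therefore gives:

**Corollary 5 (impulsive waves).** *Every datum with $\nabla u,p\in BV\cap L^\infty$ has a local solution of class $H^s$, for any given $s\in(4/3,3/2)$.*

This allows $\nabla u$ and $p$ to jump across any finite family of smooth curves, with no condition on amplitude, polarization or transversality. It does not give the fine description of the singularities obtained in [8, 9].

I do not prove uniqueness for $4/3<s<3/2$, and I do not claim that $4/3$ is optimal. The global regularity conjecture for (1) (see [14]) is not settled here.

### 1.4. Method

In the Coulomb gauge for the wave map (compare [13]), the derivatives of $u$ solve a Dirac system. The gradient of the metric and the Coulomb potential are both controlled by the Riesz potential of the energy density, that is, by the square of the Kato norm. Kato's inequality then closes the energy estimates exactly at $s=3/2$. At that endpoint, uniqueness follows from a log-Lipschitz estimate, as in Yudovich's theorem.

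To go below $3/2$ we prove a spacetime estimate for the Kato norm. It costs $1/3$ of a derivative instead of $1/2$, and it needs no time derivative of the lapse or shift. Its proof uses the short time intervals of Tataru [11] and a tube-counting argument in the spirit of [6]. The gain from localizing high-frequency waves to small balls goes back to Klainerman and Tataru [12]. Bahouri and Chemin [10] exploited a related gain for a model equation in which $\Delta g$ is quadratic in $\partial u$.

Smallness is unnecessary because the equations for $\gamma$ and $N$ both linearize to $\Delta-V$ with $V\ge0$.

## 2. Preliminaries

Write $\mathfrak g=(\gamma,N,\beta)$, and let $f(\mathfrak g)$ denote any smooth function of $\mathfrak g$ on $\{N>0\}$. Let $G$ be convolution with $\frac1{2\pi}\log|x|$. Local norms are taken on an arbitrary fixed ball, on which constants may depend.

We use inhomogeneous Littlewood–Paley projections $f_\lambda=P_\lambda f$, $\lambda=1,2,4,\dots$, with $f_{\le\lambda}=0$ for $\lambda<1$. We use these standard facts on $\mathbb R^2$ (see [15]):

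- $W^{2,3/2}\subset H^{5/3}$, $\ W^{1,3/2}\subset H^{2/3}\subset L^6$, and $H^{2/3}\cdot H^{2/3}\subset H^{1/3}\subset L^3$.
- $L^{3/2}\subset B^{-1}_{2,1}\subset H^{-1}$ and $B^1_{2,1}\subset L^\infty\cap H^1$.
- $H^{5/3}$ multiplies $H^r$ and $B^r_{2,1}$ for $|r|<5/3$, and $L^\infty\cap H^1$ multiplies $H^r$ for $|r|<1$.

We also use Kato's inequality [16]:
$$\|f\|_K\lesssim\|f\|_{H^{1/2}}. \tag{5}$$

**Lemma 2.1.** *We have $\|f_{\le\lambda}\|_\infty\lesssim\lambda^{1/2}\|f\|_K$. For $\sigma>0$,*
$$\|fv\|_{H^{\sigma-1/2}}\lesssim\|f\|_K\|v\|_{H^\sigma}+\|v\|_K\|f\|_{H^\sigma}.$$

*Proof.* The kernels $k$ of $P_\lambda$ and $P_{\le\lambda}$ are bounded in $L^1$ and satisfy $|k(x)|\lesssim\lambda/|x|$. By Cauchy–Schwarz,
$$|k*(fv)|^2\lesssim\lambda\|f\|_K^2\,\big(|k|*|v|^2\big).$$
Taking $v=1$ gives the first claim. Integrating gives $\|P_\lambda(fv)\|_2\lesssim\lambda^{1/2}\|f\|_K\|v\|_2$. Apply this to
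$$P_\lambda(fv)=P_\lambda(vf_{>\lambda/16})+P_\lambda(f_{\le\lambda/16}v_{>\lambda/16}).$$
Since $\|f_{\le\lambda/16}\|_K\lesssim\|f\|_K$ by translation invariance, square summation gives the second claim. ∎

## 3. The elliptic system for large data

In this section $M_*\le M$, and constants depend on $M$. Put $\kappa=1/(4M)$, so that $\alpha\le1-4\kappa$. Define
$$\|f\|_Y=\|\langle x\rangle^{2/3+\kappa}f\|_{L^{3/2}},\qquad X=G(Y)+\mathbb R,\qquad \|v\|_X=\|\Delta v\|_Y+\Big|\int\chi v\Big|.$$
Then $X\subset W^{2,3/2}_{loc}$. By Hölder's inequality, every $v\in X$ satisfies
$$v=\Big(\frac1{2\pi}\int\Delta v\Big)\log\langle x\rangle+O(\|v\|_X).$$
By Liouville's theorem, a function of logarithmic growth with Laplacian in $Y$ belongs to $X$. Note also that $\langle x\rangle^{2\alpha-4+6\kappa}\in Y$.

**Lemma 3.1.** *Let $V\ge0$ and $\|\langle x\rangle^\kappa V\|_Y\le C_0$. Then $v\mapsto((\Delta-V)v,\int\chi v)$ is an isomorphism $X\to Y\times\mathbb R$, and its inverse is bounded in terms of $C_0$ and $\kappa$. A nonzero solution $v\in X$ of $\Delta v=Vv$ vanishes nowhere.*

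*Proof.* Let $\Delta v=Vv$. After a change of sign, $v$ is bounded below. Then $\max(-v,0)$ is bounded and subharmonic on $\mathbb R^2$, hence constant. So $v$ does not change sign. Harnack's inequality for potentials in $L^{3/2}_{loc}$ [17] shows that $v\equiv0$ or $v$ has no zero. In particular the map is injective.

Bounded sets of $X$ are precompact for the norm $\|\langle x\rangle^{-\kappa}v\|_\infty$. So $v\mapsto Vv$ is compact from $X$ to $Y$, and the map is an isomorphism by the Fredholm alternative.

If the bound were not uniform, there would be $V_n,v_n$ with $\|v_n\|_X=1$, $(\Delta-V_n)v_n\to0$ in $Y$, and $\int\chi v_n\to0$. Pass to weak limits $V\ge0$ and $v$, with $\langle x\rangle^{-\kappa}v_n$ converging uniformly. Injectivity gives $v=0$. Then $V_nv_n\to0$ in $Y$, so $\|v_n\|_X\to0$, a contradiction. ∎

**Lemma 3.2.** *A datum satisfies $\|\gamma\|_X+\|N\|_X\lesssim1$ and $|\beta|\lesssim\langle x\rangle^{1-\kappa}$. Locally, $N\gtrsim1$ and $\|\mathfrak g\|_{W^{2,3/2}}+\|H\|_{W^{1,3/2}}\lesssim1$.*

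*Proof.* Symmetric trace-free divergence-free tensors have harmonic components, and $\operatorname{div}L=\Delta$. Hence $H=-LGj$ and $\int j=0$. This gives the local bound on $H$, and $|H|\lesssim|x|^{-2}$ for $|x|\ge2M$.

Next, $\rho\in Y$, so $\gamma\in X$, $\int\rho=2\pi\alpha$, and
$$\gamma(x)=m-\frac1{2\pi}\int\big[\log|x-y|-(\chi*\log|\cdot|)(y)\big]\rho(y)\,dy.$$
The bracket is at most $\log\langle x\rangle+C$, and $\rho\ge0$. Therefore $e^{-2\gamma}\lesssim\langle x\rangle^{2\alpha}$. It follows that $\langle x\rangle^\kappa e^{-2\gamma}\vartheta$ is bounded in $Y$, and so $\gamma$ is bounded in $X$. Lemma 3.1 and Harnack's inequality give the bounds on $N$.

Identify $\beta$ with $\beta^1+i\beta^2$ and put $\mathsf H=H_{11}+iH_{12}$. The last equation in (3) reads $\bar\partial\beta=a\mathsf H$, and $|a\mathsf H|\lesssim|x|^{-\kappa}$ for $|x|\ge2M$. Its unique normalized sublinear solution is
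$$\beta(z)=\frac1\pi\int\Big[\frac1{z-w}-\int\frac{\chi(z')}{z'-w}\,d^2z'\Big](a\mathsf H)(w)\,d^2w. \tag{6}$$
This formula gives the bounds on $\beta$. ∎

The proof also constructs $N$ and $\beta$ from any solution of the first two equations in (3) with the required asymptotics.

*Proof of Proposition 4.* Put $H=-LGj$ and $\gamma_0=-\frac12G|\nabla u|^2-(\alpha-\alpha_0)\log\langle x\rangle$. If $p\equiv0$, take $\gamma=\gamma_0$.

Otherwise seek $\gamma=\gamma_0+w$. On the sphere with area form $dA=4\langle x\rangle^{-4}dx$, the equation for $w$ is
$$-\Delta_{S^2}w+\tfrac12(\alpha-\alpha_0)=ke^{-2w},\qquad k\,dA=\tfrac12\vartheta e^{-2\gamma_0}dx.$$
Here $0\le k\not\equiv0$, and $k\in L^q(S^2)$ for some $q>1$ because $\alpha<1$. This is the Euler–Lagrange equation of the convex functional
$$\int\big(|\nabla w|^2+(\alpha-\alpha_0)w+ke^{-2w}\big)\,dA.$$
Let $\bar w=\int kw/\int k$. Poincaré's inequality gives $|\int w-4\pi\bar w|\lesssim\|\nabla w\|_2$, and Jensen's inequality gives $\int ke^{-2w}\ge e^{-2\bar w}\int k$. So the functional is coercive on $H^1(S^2)$ and has a minimizer. By Trudinger's inequality and elliptic regularity, the minimizer solves the equation and is continuous on $S^2$. ∎

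We write $\delta$ for the difference between corresponding quantities of two data, the second of which is primed.

**Lemma 3.3.** *For two data with $M_*\le M$, put $\epsilon=|\delta m|+\|\delta(|\nabla u|^2,|p|^2,j)\|_{B^{-1}_{2,1}}$. Then $|\delta\alpha|\lesssim\epsilon$, and locally*
$$\|\delta\mathfrak g\|_{L^\infty\cap H^1}+\|\delta H\|_{L^2}\lesssim\epsilon.$$

*Proof.* The tensor $\delta H=-LG\delta j$ is $O(\epsilon)$ locally in $B^0_{2,1}$, and is $O(\epsilon|x|^{-2})$ for $|x|\ge2M$. Since $H,H'\in L^6_{loc}$, the function $\delta|H|^2$ is $O(\epsilon)$ in $L^{3/2}_{loc}$, and is $O(\epsilon|x|^{-4})$ for $|x|\ge2M$.

With $V_0=\vartheta\int_0^1e^{-2(\gamma'+r\delta\gamma)}dr\ge0$, we have
$$(\Delta-V_0)\delta\gamma=-\tfrac12\delta|\nabla u|^2-\tfrac12e^{-2\gamma'}\delta\vartheta,\qquad (\Delta-e^{-2\gamma}\vartheta)\delta N=N'\big(e^{-2\gamma'}\delta\vartheta-2V_0\delta\gamma\big).$$
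The first right side is $f_1+f_2$, where $f_1$ is supported in $\overline B_M$ and $\|f_1\|_{B^{-1}_{2,1}}+\|f_2\|_Y\lesssim\epsilon$. Take a cutoff $\zeta$ equal to $1$ on $B_{2M}$. Then $\|\zeta Gf_1\|_{B^1_{2,1}}\lesssim\epsilon$, and
$$(\Delta-V_0)(\delta\gamma-\zeta Gf_1)=f_2+V_0\zeta Gf_1-[\Delta,\zeta]Gf_1$$
is $O(\epsilon)$ in $Y$. Lemma 3.1 gives the local bound on $\delta\gamma$. It also gives $|\delta\gamma|\lesssim\epsilon\log(2+|x|)$, and hence the bound on $\delta\alpha$. The same argument now applies to $\delta N$.

Finally, $\delta(a\mathsf H)=a\,\delta\mathsf H+\mathsf H'\delta a$ is $O(\epsilon)$ locally in $B^0_{2,1}$, and is $O(\epsilon|x|^{-\kappa})$ for $|x|\ge 2M$. Formula (6) bounds $\delta\beta$. ∎

**Lemma 3.4.** *Fix a datum, and replace the first equation in (3) by $H=-LG(j-\chi\int j)$. For $(|\nabla u|^2,|p|^2,j,m)$ near its given value in $L^{3/2}(B_{R+1})^4\times\mathbb R$, the modified system has a solution near the given one. It depends smoothly on these quantities, with $\gamma,N\in X$ and $\beta\in W^{2,3/2}_{loc}$.*

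*Moreover, every datum of class $H^s$ is a limit of smooth data supported in $B_{R+1}$ with the same $m$, in the sense that $(u_n,p_n)\to(u,p)$ in $H^s\times H^{s-1}$ and $\alpha_n\to\alpha$.*

*Proof.* A small perturbation of $\gamma$ in $X$ is bounded by $\kappa\log(2+|x|)$. So $\langle x\rangle^\kappa e^{-2\gamma}\vartheta\in Y$ depends smoothly on $\gamma$ and on the listed quantities. The linearization of $(\Delta\gamma+\rho,\int\chi\gamma)$ in $\gamma$ is the map of Lemma 3.1 with $V=e^{-2\gamma}\vartheta$. The implicit function theorem gives $\gamma$. Lemma 3.1 and (6) then give $N$ and $\beta$.

For the approximation, mollify $(u,p)$. We only need to restore the condition $\int j=0$, which is automatic if $u\equiv0$. If $u\not\equiv0$, compact support makes $\partial_1u$ and $\partial_2u$ linearly independent. Choose $\eta_1,\eta_2\in C_c^\infty(B_{R+1};\mathbb R^2)$ such that the matrix $\int h(\eta_k,\partial_lu)$ is invertible, and correct $p_n$ by a combination of $\eta_1,\eta_2$ with coefficients tending to zero. ∎

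## 4. Smooth solutions

**Proposition 4.1.** *Every smooth datum has a smooth solution for a short time. Along a smooth solution, $\alpha$ is constant.*

*Proof.* **Step 1: a reduced system.** Define $\mathfrak g$ and $H$ from $w=(u,p)$ and $m$ by Lemma 3.4. We first solve (4a) together with
$$\dot m=\int\chi\,(\beta\cdot\nabla\gamma+\tfrac12\operatorname{div}\beta). \tag{7}$$
In coordinates, the second equation of (4a) is $\partial_tp=\operatorname{div}(\beta p+N\nabla u)+q$, where $q$ is quadratic in $(\nabla u,p)$ with coefficients smooth in $(u,\mathfrak g)$.

Write $\|w\|_k$ for the $H^k\times H^{k-1}$ norm. Consider smooth $(w,m)$ on $[0,T]$ with the given initial values, such that
$$\operatorname{supp}w(t)\subset \overline B_{R+K_1t},\qquad \|w\|_4\le K_1,\qquad \|\partial_tw\|_3+|\dot m|\le K_2.$$
For small $T$, Lemma 3.4 applies. By interior regularity $\mathfrak g$ is bounded in $H^5_{loc}$ by $C(K_1)$, and $\partial_t\gamma$ is locally bounded by $C(K_1,K_2)$. Define the next iterate by (7) and
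$$\partial_t\tilde u=\beta\cdot\nabla\tilde u+a\tilde p,\qquad \partial_t\tilde p=\operatorname{div}(\beta\tilde p+N\nabla\tilde u)+q,$$
with $\mathfrak g$ and $q$ computed from $(w,m)$.

The energy $\int e^{-2\gamma}\tilde p^2+(\nabla\tilde u)^2+\tilde u^2$, applied to coordinate components and their derivatives, gives $\|\tilde w\|_4\le C_0+C(K_1,K_2)T$. Here $C_0$ and the propagation speed depend only on the datum. The equations then bound the time derivatives by $C(K_1)$. Choosing $K_1$, then $K_2$, then $T$, we see that the iteration preserves the class.

By Lemma 3.4, $\|\delta\mathfrak g\|_{L^\infty\cap H^1}\lesssim\|\delta w\|_1+|\delta m|$ locally. The same energy therefore shows that the iteration contracts in $C([0,T];H^1\times L^2\times\mathbb R)$ for small $T$.

For $k>4$, a bound on $\|w\|_{k-1}$ bounds $\mathfrak g$ in $H^k_{loc}$. The Moser inequalities then give
$$\|\tilde w(t)\|_k\le C_k+C_k\int_0^t(\|w\|_k+\|\tilde w\|_k).$$
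By induction, the iterates are bounded in every Sobolev norm, so the limit is smooth.

Outside the support, rescaled interior estimates give $\nabla^kH=O(|x|^{-2-k})$, $\nabla^k(\gamma,N)=O(|x|^{-k}\log|x|)$ and $\nabla^k\beta=O(|x|^{1-\kappa-k})$. In particular $W=O(|x|^{-2}\log^2|x|)$.

**Step 2: the equation for $H$.** Let $P=\int j$, $\tilde j=j-\chi P$ and $S_{ik}=h(\partial_iu,\partial_ku)^{TF}$. From (4a),
$$\partial_tj_k=\partial_i(\beta^ij_k+NS_{ik})+j_l\partial_k\beta^l+\tfrac12|\nabla u|^2\partial_kN+\tfrac12\partial_k(a|p|^2)+\tfrac12|p|^2\partial_ka.$$
We compute $\partial_iW_{ik}$ using $\operatorname{div}H=-\tilde j$, $L\beta=2aH$ and $H_{il}H_{lk}=\frac12|H|^2\delta_{ik}$. The terms containing $\beta$ contribute
$$-\partial_i(\beta^i\tilde j_k)-\tilde j_l\partial_k\beta^l+\tfrac12\partial_k(a|H|^2)+\tfrac12|H|^2\partial_ka.$$
The other terms contribute $-\partial_i(NS_{ik})$ and
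$$-\tfrac12\partial_k\Delta N+\Delta\gamma\,\partial_kN+\Delta N\,\partial_k\gamma=-\tfrac12\partial_k(a\vartheta)-\tfrac12|\nabla u|^2\partial_kN-\tfrac12\vartheta\,\partial_ka.$$
Adding these identities gives
$$\partial_tj_k+\partial_iW_{ik}=P_k\operatorname{div}(\chi\beta)+\chi P_l\partial_k\beta^l.$$
Integration yields $\dot P_k=P_l\int\chi\,\partial_k\beta^l$, so $P\equiv0$. Hence $\partial_tH-W$ is symmetric, trace-free and divergence-free, and it tends to zero at infinity. It therefore vanishes.

**Step 3: maximality.** Put $\eta=\partial_t\gamma-\beta\cdot\nabla\gamma-\frac12\operatorname{div}\beta$ and $\mathcal Df=\partial_tf-\operatorname{div}(\beta f)$. From (4a) and $\partial_tH=W$,
$$\begin{aligned}
\mathcal D(\tfrac12|\nabla u|^2)&=h(\partial_ku,D_k(ap))+aH_{ik}S_{ik},\\
\mathcal D(\tfrac12e^{-2\gamma}|p|^2)&=h(ap,D_k\partial_ku)+e^{-2\gamma}j\cdot\nabla N-\eta e^{-2\gamma}|p|^2,\\
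\mathcal D(\tfrac12e^{-2\gamma}|H|^2)&=-H_{ik}\partial_i(e^{-2\gamma}\partial_kN)-aH_{ik}S_{ik}-\eta e^{-2\gamma}|H|^2.
\end{aligned}$$
With $J_i=aj_i-e^{-2\gamma}H_{ik}\partial_kN$, the sum is $\mathcal D\rho=\operatorname{div}J-e^{-2\gamma}\vartheta\eta$. On the other hand, $\rho=-\Delta\gamma$ and $L\beta=2aH$ give
$$\mathcal D\rho=-\Delta\eta-\partial_i\big(2aH_{ik}\partial_k\gamma+\partial_k(aH_{ik})\big)=-\Delta\eta+\operatorname{div}J.$$
Thus $\Delta\eta=e^{-2\gamma}\vartheta\eta$. Since $\partial_t\gamma\in X$, the function $\eta$ has logarithmic growth, and $\int\chi\eta=0$ by (7). Lemma 3.1 gives $\eta=0$. This proves (4b).

By (4b) and the decay estimates, $\partial_t\gamma$ is bounded. So $\alpha$ is constant. ∎

## 5. Energy estimates and uniqueness

### 5.1. The Coulomb gauge

Identify a tangent vector $v$ of the target with the complex number $[v]=\sqrt2\,v^\varphi+\frac i{\sqrt2}e^{-2\varphi}v^\omega$. This is an isometry. With $\varpi_\mu=-e^{-2\varphi}\partial_\mu\omega$, we have $[D_\mu v]=(\partial_\mu+i\varpi_\mu)[v]$.

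Put $\Theta=\partial_kG\varpi_k$. For $\mu=t,1,2$ define
$$A_\mu=\varpi_\mu-\partial_\mu\Theta,\qquad \psi_\mu=e^{i\Theta}[\partial_\mu u],\qquad \psi_0=e^{i\Theta}[p],\qquad \Psi=(\psi_0,\psi_1,\psi_2).$$
Then $\psi_t=a\psi_0+\beta^k\psi_k$. Since $\partial_\mu\varpi_\nu-\partial_\nu\varpi_\mu=2\operatorname{Im}(\bar\psi_\mu\psi_\nu)$,
$$A_\mu=2\,\partial_kG\operatorname{Im}(\bar\psi_k\psi_\mu). \tag{8}$$
The quantities $|\nabla u|^2$, $|p|^2$ and $j$ are real quadratic forms in $\Psi$ with constant coefficients.

**Lemma 5.1.** *Let $\sigma\ge1/3$. A sequence $(u_n,p_n)$ supported in a fixed ball is bounded (respectively convergent) in $H^{1+\sigma}\times H^\sigma$ if and only if $\Psi_n$ is bounded (respectively convergent) in $H^\sigma$.*

*Proof.* The forward implications follow from the product rules, since $\Theta\in H^{1+\sigma}_{loc}$.

Conversely, a bound on $\|\Psi\|_{L^3}$ bounds $\varphi$, then $\omega$, then $\Theta$ in $W^{1,3}_{loc}$. Now $(p,\nabla u)$ is obtained from $\Psi$ by applying a matrix smooth in $(\varphi,\Theta)$, and $W^{1,3}$ multiplies $H^r$ for $0\le r\le1$. This proves boundedness for $\sigma\le1$, and iteration proves it for all $\sigma$.

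Suppose $\Psi_n$ converges. Every subsequence has a further subsequence along which $u_n$ and $\Theta_n$ converge in $H^{\sigma+3/4}_{loc}$. Along it, $(p_n,\nabla u_n)$ converges in $H^\sigma$.

It remains to see that $\Psi$ determines $(u,p)$. By (8) it determines $A_1,A_2$, and hence $\Theta$ outside the ball. On almost every horizontal line, $(\varphi,\omega,\Theta)$ solves an ODE that is smooth in the unknowns, with locally integrable coefficients $\psi_1,A_1$. Uniqueness for this ODE finishes the proof. ∎

### 5.2. A Dirac system

Equations (4a) and the identity $D_\mu\partial_\nu u=D_\nu\partial_\mu u$ give
$$(\partial_t-\beta\cdot\nabla)\psi_0-N\partial_k\psi_k\simeq0,\qquad (\partial_t-\beta\cdot\nabla)\psi_k-a\,\partial_k\psi_0\simeq0,\qquad \partial_1\psi_2-\partial_2\psi_1\simeq0. \tag{9}$$
Here $\simeq$ means equality up to terms of the form $f(\mathfrak g)(\nabla\mathfrak g)\Psi$ and $f(\mathfrak g)A\Psi$.

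Let $\tau_1,\tau_2$ be the first two Pauli matrices, and set
$$c=Ne^{-\gamma},\qquad Z=e^{-\gamma}\psi_0I+\psi_1\tau_1+\psi_2\tau_2.$$
We have $(\tau\cdot\nabla)(\psi_k\tau_k)=\partial_k\psi_k+\tau_1\tau_2(\partial_1\psi_2-\partial_2\psi_1)$. Using (9), and (4b) for $\partial_t\gamma$, we obtain
$$(\partial_t-\beta\cdot\nabla-c\,\tau\cdot\nabla)Z=\mathcal BZ. \tag{10}$$
Here $\mathcal B$ is a linear map on $2\times2$ matrices whose entries are sums of terms $f(\mathfrak g)\nabla\mathfrak g$ and $f(\mathfrak g)A$. No time derivative of $N$ or $\beta$ occurs.

These computations are valid for solutions of class $H^{3/2}$. Indeed, for such solutions $u,\Theta,\gamma\in W^{1,4}_{loc}$ and $p\in L^4_{loc}$ in spacetime, so the chain and product rules apply.

For the rest of this section $M_*(t)\le M$, and constants depend on $M$. Take a cutoff $0\le\zeta\le1$ equal to $1$ on $B_{2M}$. In (10) we replace $\beta,c,\mathcal B$ by $\zeta\beta$, $\zeta c+1-\zeta$, $\zeta\mathcal B$, without changing notation. Then $|\beta|\lesssim1$ and $c\approx1$. Put
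$$\Gamma=(\nabla\beta,\nabla c,\mathcal B),\qquad \Lambda=1+\|\Psi\|_K^2\approx1+\|Z\|_K^2.$$

**Lemma 5.2.**

(a) *$\|\Gamma\|_\infty\lesssim\Lambda$, and locally $|\nabla\mathfrak g|\lesssim\Lambda$.*

(b) *$\|\Gamma\|_{H^{\sigma+1/2}}\lesssim1+\Lambda^{1/2}\|Z\|_{H^\sigma}$ for $0<\sigma\le3/4$.*

(c) *For $\sigma\ge1/2$, a bound on either $\|Z\|_{H^\sigma}$ or $\|\Psi\|_{H^\sigma}$ gives a bound on the other, on $\|\Gamma\|_{L^\infty\cap H^{\sigma+1/2}}$, and on $\mathfrak g$ in $H^{\sigma+3/2}_{loc}$.*

*Proof.* We have $H=L\beta/(2a)$ and $\Delta\beta_k=2H_{ik}\partial_ia-2aj_k$. So (3) has the schematic form
$$\Delta\mathfrak g=f(\mathfrak g)\,Z\cdot Z+f(\mathfrak g)\,\nabla\mathfrak g\cdot\nabla\mathfrak g. \tag{11}$$
By Lemma 3.2, $f(\mathfrak g)$ is bounded in $H^{5/3}_{loc}$, and the last term is bounded in $H^{1/3}_{loc}\subset L^3_{loc}$. The interior estimate
$$|\nabla\mathfrak g(x)|\lesssim\|\mathfrak g\|_{L^\infty(B(x,1))}+\int_{B(x,1)}\frac{|\Delta\mathfrak g(y)|}{|x-y|}\,dy,$$
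together with (8), gives (a).

By Lemma 2.1, $\|Z\cdot Z\|_{H^{\sigma-1/2}}\lesssim\Lambda^{1/2}\|Z\|_{H^\sigma}$. Using this in (11) and (8) gives (b).

For (c), inequality (5) bounds $\Lambda$, so $\nabla\mathfrak g$ is locally bounded in $L^\infty\cap H^1$. If it is locally bounded in $L^\infty\cap H^r$ with $r\ge1$, the right side of (11) is locally bounded in $H^{\min(r,\sigma-1/2)}$. Iterating gives the bound on $\mathfrak g$. The same argument works with $\Psi$ in place of $Z$, and the other bounds follow from (8) and the product rules. ∎

### 5.3. Energy estimates

Let $z$ solve the linear equation (10), and put $F_\lambda=(\partial_t-\beta\cdot\nabla-c\,\tau\cdot\nabla)z_\lambda$. Then
$$\|F_\lambda\|_2\lesssim\|\Gamma\|_\infty\|z_{>\lambda/16}\|_2+\sum_{\mu\approx\lambda}\|\Gamma_\mu\|_2\,\|z_{\le\lambda/16}\|_\infty. \tag{12}$$
To see this, split $z$ at frequency $\lambda/16$ in the commutators and in $P_\lambda(\mathcal Bz)$. For the high part use Friedrichs' bound $\|[P_\lambda,b]\nabla f\|_2\lesssim\|\nabla b\|_\infty\|f\|_2$. For the low part, only frequencies $\mu\approx\lambda$ of the coefficients contribute.

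Since the $\tau_k$ are Hermitian, $\frac d{dt}\|z_\lambda\|_2\lesssim\|\Gamma\|_\infty\|z_\lambda\|_2+\|F_\lambda\|_2$. Take $z=Z$ and $0<\sigma\le3/4$. With the Littlewood–Paley norm on $H^\sigma$, Lemmas 2.1 and 5.2 give
$$\Big(\sum_\lambda\lambda^{2\sigma}\|F_\lambda\|_2^2\Big)^{1/2}\lesssim\Lambda(1+\|Z\|_{H^\sigma}),\qquad \frac d{dt}\|Z\|_{H^\sigma}\lesssim\Lambda(1+\|Z\|_{H^\sigma}). \tag{13}$$

**Lemma 5.3.** *Let $\sigma\ge1/2$, and let $\Gamma$ be bounded in $L^\infty([0,T];L^\infty\cap H^{\sigma+1/2})$. Then the linear flow of (10) is bounded on $H^r$ for $0<r<\sigma+1/2$. If $z\in L^\infty H^{1/2}$ solves (10) with an additional source $F$, then*
$$\|z(t)\|_{H^{-1/2}}\lesssim\|z(0)\|_{H^{-1/2}}+\int_0^t\|F\|_{H^{-1/2}}.$$

*Proof.* Bernstein's inequality gives $\|z_{\le\lambda}\|_\infty\lesssim\lambda^{\sigma+1/2-r}\|z\|_{H^r}$. So (12) and Gronwall's inequality give the a priori bound in $H^r$. Existence follows by mollifying the coefficients, and uniqueness follows from the $L^2$ estimate. The adjoint equation has the same form. Pairing $z$ with its backward $H^{1/2}$ solutions gives the last claim. ∎

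### 5.4. Differences at the endpoint

**Proposition 5.4.** *For two solutions on $[0,T]$ with $M_{3/2}(t)\le M$, the quantity $d=\|\delta\Psi\|_{H^{-1/2}}+|\delta m|$ satisfies*
$$d(t)\lesssim d(0)+\int_0^td\,\log(2+1/d)\,dt'.$$
*Consequently the solutions coincide if $d(0)=0$, and $\sup_{[0,T]}d\to0$ as $d(0)\to0$.*

*Proof.* We have
$$\|fP_\lambda k\|_{H^{1/2}}\lesssim\|f\|_{H^{1/2}}\|P_\lambda k\|_{L^\infty\cap H^1}\lesssim\lambda\|f\|_{H^{1/2}}\|k\|_2.$$
By duality, $\|P_\lambda(fv)\|_2\lesssim\lambda\|f\|_{H^{1/2}}\|v\|_{H^{-1/2}}$. Also $H^{1/2}\cdot H^{1/2}\subset L^2$. So every real quadratic form $Q$ with constant coefficients satisfies
$$\|\delta Q(\Psi)\|_{B^{-1}_{2,1}}\lesssim\sum_\lambda\min(d,\lambda^{-1})\lesssim\epsilon:=d\log(2+1/d).$$
Lemma 3.3 and (8) now give, locally, $\|\delta\mathfrak g\|_{L^\infty\cap H^1}+\|\delta A\|_2\lesssim\epsilon$.

Subtract the two copies of (9). Then $\delta\Psi$ solves (9) with the coefficients of the first solution, and with sources of the forms
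$$\delta(f(\mathfrak g))\nabla\Psi',\qquad \delta(f(\mathfrak g)\nabla\mathfrak g)\Psi',\qquad \delta(f(\mathfrak g)A)\Psi'.$$
The first is $O(\epsilon)$ in $H^{-1/2}$, because $L^\infty\cap H^1$ multiplies that space. The others are $O(\epsilon)$ in $L^2\cdot L^4\subset L^{4/3}\subset H^{-1/2}$.

Hence $e^{-\gamma}\delta\psi_0I+\delta\psi_k\tau_k$ solves (10) with a source that is $O(\epsilon)$ in $H^{-1/2}$. Apply Lemmas 5.2(c) and 5.3. Equation (7), which follows from (4b), gives $|\delta\dot m|\lesssim\epsilon$. This proves the inequality. The consequences follow from Osgood's lemma and Lemmas 5.1 and 3.3. ∎

### 5.5. Continuation

**Proposition 5.5.** *Suppose a smooth solution on $[0,T)$, $T<\infty$, has $M_*\le M$ and $\int_0^T\Lambda\,dt\le M$. Then for each $s\ge4/3$, $\sup_tM_s$ is bounded in terms of $s$, $M$ and $M_s(0)$. The solution extends smoothly beyond $T$.*

*Proof.* For $s\le3/2$ use (13) and Lemma 5.1. For larger $s$, Lemmas 5.2(c) and 5.3 raise the bound on $Z$ from $H^\sigma$ to $H^{\min(\sigma+1/4,\,s-1)}$, starting from $\sigma=1/2$.

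By the equations, $(u,p,m)$ therefore converges smoothly as $t\to T$. By Lemmas 3.2 and 3.3 the limit is a smooth datum, and Proposition 4.1 applies to it. ∎

## 6. A spacetime estimate for the Kato norm

**Proposition 6.1.** *Let $T\le1$. Let $\beta$ and $c$ be smooth and real on $[0,T]\times\mathbb R^2$, with $|\beta|\lesssim1$, $c\approx1$ and $\int_0^T\|\nabla(\beta,c)\|_\infty\,dt\le1$. Let $\lambda\ge2$, and let $z$ be $\mathbb C^2$-valued with spatial frequencies in $\lambda/2\le|\xi|\le2\lambda$. If*
$$(\partial_t-\beta\cdot\nabla-c\,\tau\cdot\nabla)z=F,$$
*then*
$$\|z\|_{L^2_tK}\lesssim\lambda^{1/3}(\log\lambda)\,E,\qquad E:=\|z\|_{L^\infty L^2}+\|F\|_{L^1L^2}.$$

*Proof.* By (5) we may assume $\lambda$ is large. Put $\theta=\lambda^{-1/3}$ and $\ell=\theta^2$. Thus $\lambda\theta=\ell^{-1}$ and $\lambda\ell=\theta^{-1}$.

**Step 1: reduction to transport equations.** Let $n$ range over a maximal $\theta$-separated subset of the unit circle. Choose smooth symbols $q_n$ that sum to $1$ on the frequency support of $z$, each adapted to a sector of radius $\approx\lambda$ and angle $O(\theta)$ around $n$. For $\nu=(n,\pm)$ put
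$$Q_\nu(\xi)=\tfrac12\,q_n(\xi)\big(I\pm\tau\cdot\xi/|\xi|\big),\qquad z_\nu=Q_\nu(-i\nabla)z.$$
Then $z=\sum_\nu z_\nu$. The $\ell^2$-valued symbol $Q=(Q_\nu)_\nu$ satisfies $|\nabla_\xi^kQ|\lesssim\ell^k$ for all $k$. We claim that for scalar $b$,
$$\Big(\sum_\nu\|[Q_\nu,b]f\|_2^2\Big)^{1/2}\lesssim\ell\,\|\nabla b\|_\infty\|f\|_2. \tag{14}$$

Tile the plane by squares of side $\ell$, and take two of them, $S$ and $S'$, at distance $D\ge\ell$. Let $\zeta$ be supported in the unit ball and equal to $1$ near $0$. The operator $1_SQ1_{S'}$ is unchanged if the kernel of $Q$ is multiplied by $1-\zeta(\cdot/D)$. All moments of $\hat\zeta$ of positive order vanish, so by Taylor's formula the new symbol is $O((\ell/D)^{10})$. Thus $\|1_SQ1_{S'}\|\lesssim\langle D/\ell\rangle^{-10}$ for all pairs of squares.

Subtracting from $b$ its value at a point of $S$ gives $\|1_S[Q,b]1_{S'}\|\lesssim\ell\|\nabla b\|_\infty\langle D/\ell\rangle^{-9}$. Schur's test proves (14).

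The operator $\tau\cdot\nabla$ commutes with $Q_\nu$, and it acts on $z_\nu$ with symbol $\pm i|\xi|$. On the support of $q_n$ we have $|\xi|-n\cdot\xi=O(\lambda\theta^2)=O(\theta^{-1})$. Together with (14), this yields
$$(\partial_t-v_\nu\cdot\nabla)z_\nu=F_\nu,\qquad v_\nu=\beta\pm cn,$$
where
$$\Big(\sum_\nu\|F_\nu\|_2^2\Big)^{1/2}\lesssim\theta^{-1}\big(1+\|\nabla(\beta,c)\|_\infty\big)\|z\|_2+\|F\|_2. \tag{15}$$

**Step 2: a fixed-time bound.** Define $b_\nu(t,x)\ge0$ by
$$b_\nu(t,x)^2=\int|z_\nu(t,y)|^2\langle(y-x)/\ell\rangle^{-20}dy.$$
We claim that
$$\|z(t)\|_K^2\lesssim\ell^{-1}\|z(t)\|_2^2+\ell^{-1}\log\lambda\ \sup_x\Big(\sum_\nu b_\nu(t,x)\Big)^2. \tag{16}$$

In the definition of the Kato norm, the region $|y-x|\ge\ell$ gives the first term. For the remaining region, choose a Schwartz function $\phi$ with compact Fourier support and $|\phi|\ge1$ on the unit ball. Put $w(y)=\phi(y/\ell)z_\nu(t,x+y)$. Then $\|w\|_2\lesssim b_\nu(t,x)$. The Fourier support of $w$ lies in a rectangle of length $O(\lambda)$ along $n$ and width $O(\ell^{-1})$.

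Bernstein's inequality in the direction perpendicular to $n$ gives $\int_{|y|\le r}|w|^2\lesssim(r/\ell)\|w\|_2^2$. In both directions it gives $\|w\|_\infty^2\lesssim\lambda\ell^{-1}\|w\|_2^2$. Use the first bound for dyadic $r$ between $\lambda^{-1}$ and $\ell$, and the second for $|y|\le\lambda^{-1}$. The result is
$$\int_{|y-x|\le\ell}\frac{|z_\nu(t,y)|^2}{|x-y|}\,dy\lesssim\ell^{-1}\log\lambda\ b_\nu(t,x)^2.$$
The triangle inequality in this weighted $L^2$ space proves (16).

**Step 3: counting tubes.** Divide $[0,T]$ into $O(\theta^{-1})$ intervals $I$ with $\int_I(1+\|\nabla(\beta,c)\|_\infty)\,dt\le\theta$. We show that on each of them
$$\int_I\sup_x\Big(\sum_\nu b_\nu(t,x)\Big)^2dt\lesssim\theta\,(\log\lambda)\,E^2. \tag{17}$$
Summing (17) over $I$ and using (16) then proves the proposition, since $\ell^{-1}=\lambda^{2/3}$.

Let $\Phi_\nu^{t,t'}$ be the flow of $-v_\nu$ from time $t'$ to time $t$. These maps are uniformly bi-Lipschitz. Let $t_0$ be the left endpoint of $I$, and put
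$$f_\nu(y)=|z_\nu(t_0,y)|+\int_I|F_\nu(t,\Phi_\nu^{t,t_0}y)|\,dt.$$
Then $|z_\nu(t,\Phi_\nu^{t,t_0}y)|\le f_\nu(y)$ for $t\in I$. For $k\in\mathbb Z^2$, let $f_{\nu,k}$ be the $L^2$ norm of $f_\nu$ on $\ell k+[0,\ell]^2$. By (15) and the choice of $I$, we have $\sum_{\nu,k}f_{\nu,k}^2\lesssim E^2$.

Let $x(t)$ be any measurable function. A change of variables gives
$$\sum_\nu b_\nu(t,x(t))\lesssim(\mathcal Tf)(t):=\sum_{\nu,k}f_{\nu,k}\,\big\langle k-\ell^{-1}\Phi_\nu^{t_0,t}x(t)\big\rangle^{-10}.$$
It suffices to show that $\mathcal T$, acting from square-summable sequences to $L^2(I)$, satisfies $\|\mathcal T\|^2\lesssim\theta\log\lambda$ uniformly in $x(\cdot)$. By the bi-Lipschitz property, the kernel of $\mathcal T\mathcal T^*$ obeys
$$0\le\mathcal K(t,t')\lesssim\sum_\nu\big\langle\ell^{-1}\big(x(t)-\Phi_\nu^{t,t'}x(t')\big)\big\rangle^{-10}.$$

During $I$ a trajectory moves a distance $O(\theta)$, and $\int_I\|\nabla v_\nu\|_\infty\lesssim\theta$. Therefore
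$$\Phi_\nu^{t,t'}y=y-\int_{t'}^t\beta(r,y)\,dr\ \mp\ n\int_{t'}^tc(r,y)\,dr+O(\theta^2).$$
The error is $O(\ell)$. For each choice of sign, as $n$ varies, the main terms lie on one circle and are spaced $\gtrsim\theta|t-t'|$ apart. There are $O(\theta^{-1})$ of them. Hence
$$\mathcal K(t,t')\lesssim\min\Big(\theta^{-1},\ 1+\frac{\ell}{\theta|t-t'|}\Big)\lesssim\min\Big(\theta^{-1},\ \frac\theta{|t-t'|}\Big).$$
Thus $\int_I\mathcal K(t,t')\,dt'\lesssim\theta\log\lambda$, and Schur's test gives (17). ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

In view of the persistence statement, it suffices to treat $4/3<s\le3/2$. Put $\sigma=s-1$.

**Smooth data.** Consider the maximal smooth solution given by Propositions 4.1 and 5.4. Let $\epsilon\in(0,1)$ be a small constant depending on $s$ and $M$. Let $[0,T']$ be an interval of existence with
$$\int_0^{T'}\Lambda\,dt\le\epsilon. \tag{18}$$
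We claim that on this interval
$$R(t)\le M+1,\qquad \|\gamma(t)-\gamma(0)\|_{L^\infty(B_{M+1})}\le1,\qquad \|Z(t)\|_{H^\sigma}\le\|Z(0)\|_{H^\sigma}+1.$$

As long as these bounds hold, $M_*(t)$ is bounded in terms of $s$ and $M$, because $\alpha$ is constant and $H^\sigma\subset L^3$. So the estimates of Section 5 apply, with constants depending only on $s$ and $M$. The support spreads at bounded speed. By (4b) and Lemma 5.2(a), $|\partial_t\gamma|\lesssim\Lambda$ locally. By (13), $\frac d{dt}\|Z\|_{H^\sigma}\lesssim\Lambda$. Each of the three quantities therefore grows by at most $C\epsilon$. For small $\epsilon$ the claim follows by continuity.

Decreasing $\epsilon$, we also have $\int_0^{T'}\|\nabla(\beta,c)\|_\infty\le1$. Fix this $\epsilon$. By (13),
$$\|Z_\lambda\|_{L^\infty L^2}+\|F_\lambda\|_{L^1L^2}\lesssim\lambda^{-\sigma}.$$
Apply (5) and Proposition 6.1 to the columns of $Z_\lambda$:
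$$\|Z\|_{L^2([0,T'];K)}\lesssim\sum_\lambda\min\big((T'\lambda)^{1/2},\ \lambda^{1/3-\sigma}\log(2\lambda)\big).$$
Since $\sigma>1/3$, the right side tends to $0$ with $T'$.

So there is $T(s,M)>0$ such that, for $T'\le T(s,M)$, the bound (18) implies $\int_0^{T'}\Lambda\le\epsilon/2$. By continuity and Proposition 5.5, the smooth solution exists on $[0,T(s,M)]$ and obeys all the stated bounds.

**Rough data.** Approximate a datum of class $H^{s'}$, $s'\ge s$, by the smooth data of Lemma 3.4. For large $n$ these have $M_s\le M+2$. Their solutions exist on a common interval, with $M_{s'}(t)$ uniformly bounded.

The equations bound $\partial_t(u_n,p_n,m_n)$ in $L^2\times H^{-1}\times\mathbb R$. By Arzelà–Ascoli, a subsequence converges in $C([0,T];H^{4/3}\times H^{1/3}\times\mathbb R)$. All quadratic expressions in $(\nabla u_n,p_n)$ then converge in $C([0,T];L^{3/2})$. By Lemma 3.3, $\mathfrak g_n$ converges locally in $L^\infty\cap H^1$ and $H_n$ converges locally in $L^2$, uniformly in $t$.

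Writing $\beta\cdot\nabla H=\operatorname{div}(\beta H)-H\operatorname{div}\beta$, we can pass to the limit in every term of (3) and (4). The conditions at infinity follow from the uniform bounds of Lemma 3.2. The limit has the prescribed initial datum by Lemma 3.3, and it inherits the bound on $M_{s'}$. ∎

### Proof of Theorem 2

Uniqueness is Proposition 5.4.

Put $\sigma=s-1\ge1/2$, and consider a convergent sequence of data with $M_s\le M$. By Theorem 1 the solutions have $M_s(t)$ uniformly bounded. By Proposition 5.4, $(\Psi_n,m_n)\to(\Psi,m)$ in $C([0,T];H^{-1/2}\times\mathbb R)$.

By Lemmas 3.3 and 5.2(c) and interpolation, $\gamma_n\to\gamma$ in $C([0,T];H^{\sigma+1}_{loc})$. Hence $Z_n\to Z$ in $C([0,T];H^{-1/2})$, and $Z_n(0)\to Z(0)$ in $H^\sigma$.

Let $U_n(t)$ be the linear flow of (10) with the coefficients of the $n$-th solution. Write
$$Z_n(t)=U_n(t)P_{\le\mu}Z_n(0)+U_n(t)P_{>\mu}Z_n(0).$$
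By Lemma 5.3, the first term is bounded in $H^{\sigma+1/4}$ by $C(\mu)$. The second tends to $0$ in $H^\sigma$ as $\mu\to\infty$, uniformly in $n$ and $t$. Therefore
$$\lim_{\lambda\to\infty}\ \sup_{n,t}\|P_{>\lambda}Z_n(t)\|_{H^\sigma}=0.$$
Applied to a constant sequence, this shows that $Z\in C([0,T];H^\sigma)$. In general it upgrades the convergence to $C([0,T];H^\sigma)$. The same then holds for $\Psi_n$, and Lemma 5.1 transfers both statements to $(u,p)$. ∎

### Proof of Theorem 3

If $M_s(t_n)$ were bounded along a sequence $t_n\to T_*$, Theorem 1 and uniqueness would extend the solution. This proves the first claim.

If $M_*$ is bounded, then $\int_0^{T_*}\Lambda=\infty$ by Proposition 5.5. This is the claim about the Kato norm.

For the $L^4$ norm, split the Kato integral at distances $r<1$ and $1$. Hölder's inequality gives
$$\Lambda\lesssim1+(\log\tfrac1r)^{1/2}\|\Psi\|_{L^4}^2+r^{1/2}\|\Psi\|_{L^8}^2.$$
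Put $y=2+\|Z\|_{H^{3/4}}$ and $r=y^{-4}$. Since $H^{3/4}\subset L^8$, we get $\Lambda\lesssim(1+\|\Psi\|_{L^4}^2)\log y$. By (13),
$$\frac d{dt}\log y\lesssim(1+\|\Psi\|_{L^4}^2)\log y.$$
If $\int_0^{T_*}\|\Psi\|_{L^4}^2\,dt$ were finite, $y$ would be bounded. Then $\Lambda$ would be bounded by (5), a contradiction. ∎
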